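\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\DD{\mathbb D}
\def\O{\mathcal O}
\def\G{\mathcal G}
\def\M{\mathcal M}
\def\K{\mathcal K}
\def\LL{\mathcal L}
\def\B{\mathcal B}
\def\m{\mathfrak m}
\def\gr{\operatorname{gr}}
\def\geq{\geqslant}
\def\leq{\leqslant}

\begin{document}

\title[Quasihomogeneous Complete Intersections]{The $\mu$-Constant Stratum of Quasihomogeneous Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Given a quasihomogeneous isolated complete intersection singularity of dimension at least two, we show that the $\mu$-constant stratum of its semi-universal deformation is the linear space of deformations of non-negative weight. This extends Varchenko's theorem on hypersurfaces to arbitrary codimension, with no condition on the weights, the degrees or the equations.
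\end{abstract}

\maketitle

\section{Introduction-Main Results}
\label{sec:1}

Let $X=f^{-1}(0)\subset(\C^n,0)$ be an isolated complete intersection singularity (\textsc{icis}) of dimension $m=n-c\geq 1$, where the components of $f=(f_1,\dots,f_c)$ have no linear terms. Its Milnor number $\mu$ is the middle Betti number of its Milnor fiber. If $h_1,\dots,h_\tau$ represent a basis of
\[T^1_X=\frac{\O_X^c}{\langle\partial_{x_1}f,\dots,\partial_{x_n}f\rangle},\]
then $f+\sum s_jh_j$ defines a semi-universal deformation of $X$, with base $S=(T^1_X,0)$ (c.f. \cite{Lo}). The {\it $\mu$-constant stratum} $S_\mu\subset S$ is the set of parameters whose fiber has a singular point with the same Milnor number $\mu$. It can be singular even for hypersurfaces, as I. Luengo showed in \cite{Lu}.

Suppose now that $X$ is quasihomogeneous: the $x_j$ have positive integer weights $w_j$, and the $f_i$ are weighted homogeneous of degrees
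\[d_1\geq d_2\geq\dots\geq d_c.\]
A vector of polynomials has weight $\nu$ if its $i$-th component has degree $d_i+\nu$. This grades $T^1_X$, and we choose the $h_j$ homogeneous. Let $S_+\subset S$ be the subspace spanned by the vectors of non-negative weight. The deformation over $S_+$ has constant Milnor number \cite{GH} and is topologically trivial \cite{Da}, so $S_+\subseteq S_\mu$.

For hypersurfaces, a theorem of A. N. Varchenko \cite{Va} says that $S_\mu=S_+$. It proved V. I. Arnol'd's conjecture \cite{Ar} that the modality of a quasihomogeneous function equals its inner modality, and it is the basis of G.-M. Greuel's equimultiplicity theorem \cite{Gr3}. The proof depends on the constancy of the spectrum along $S_\mu$.

Much of the quasihomogeneous theory is known in higher codimension. One has $\mu=\tau$ \cite{Gr2}, and both $\mu$ and the graded pieces of $T^1_X$ are computed by the weights and degrees \cite{GH}, \cite{Al}. Constancy of $\mu$ implies constancy of the topological type if $m\neq 2$ \cite{Pa}, and the corresponding statement for surfaces in $\C^3$ was obtained recently in \cite{OAI}. These results do not identify $S_\mu$, and we know of no answer in the literature to the following question for $c\geq 2$:

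\medskip
\noindent ``{\it Does every $\mu$-constant deformation of a quasihomogeneous \textsc{icis} have non-negative weight?}''
\medskip

Varchenko's argument does not carry over. The spectrum of an \textsc{icis} \cite{ES} involves the total space of a smoothing, whose Milnor number is not controlled by the hypothesis. Moreover the natural homogeneous choice, which is to regard $f_1$ as a function on $\{f_2=\dots=f_c=0\}$, may not give a smoothing at all.

\begin{ex}\label{ex}
Let $f_1=z^2+x_1^4+\dots+x_6^4$ and $f_2=x_1^3+\dots+x_6^3$, where $z$ has weight $2$ and the $x_j$ have weight $1$. Then $X$ is an \textsc{icis}. But $\{f_2=0\}$ is singular along the $z$-axis, so every fiber $\{f_1=u,\ f_2=0\}$ is singular.
\end{ex}

Our main result answers the question in all dimensions $m\geq 2$.

\begin{thm}\label{thm-main}
Let $X$ be a quasihomogeneous \textsc{icis} of dimension $m\geq 2$. Then $S_\mu=S_+$.
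\end{thm}

By versality and \cite{Da} we obtain at once the following

\begin{cor}
The stratum $S_\mu$ is smooth, of dimension $\sum_{\nu\geq0}\dim (T^1_X)_\nu$. Every $\mu$-constant deformation of $X$ over a reduced base is isomorphic to a deformation by terms of non-negative weight, and is topologically trivial.
\end{cor}

The theorem reduces to a statement on one-parameter families of affine varieties.

\begin{defn}
A {\it negative unfolding} of $f$ is a polynomial map
\[\Phi(x,\lambda)=f(x)+\sum_{j\geq k}\lambda^jg_j(x),\quad k\geq 1,\]
where $g_j$ has weight $-j$ and the class of $g_k$ in $T^1_X$ is non-zero. We give $\lambda$ the weight $1$, and we put $X_1=\{x\in\C^n:\Phi(x,1)=0\}$.
\end{defn}

We have to show that $X_1$ has no singular point with Milnor number $\mu$. The proof depends on the sign of
\[\rho=\sum_{j=1}^n w_j-\sum_{i=1}^c d_i,\]
which is the weight of the form $\omega=dx/df$ and is positive exactly when $X$ is rational. The case $\rho>0$ is Theorem \ref{thm-main1} and takes up most of the paper. Following Varchenko, we study the order of the periods of $\omega$. In place of one smoothing direction we use a flag of subspaces, which may lie in the discriminant. The main ingredients are some bounds on the weights of Hodge filtrations, given in Section \ref{sec:2}, and their application to the Gauss-Manin system in Section \ref{sec:3}. The case $\rho\leq0$ is Theorem \ref{thm-main2}. There we construct an Euler vector field on $X_1$, using a vanishing theorem of H. Esnault and E. Viehweg and S. Ishii's semicontinuity of plurigenera.

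We remark that the last argument uses normality, and we make no claim about curves.

\section{Graded Hodge Modules and their Weights}
\label{sec:2}

Let $B$ be an affine space whose coordinates have positive weights. We denote by $\O$ its coordinate ring, by $\m$ the ideal of the origin, and by $\chi$ the Euler vector field. By a Hodge module we mean an algebraic mixed Hodge module in the sense of M. Saito \cite{Sa1}, \cite{Sa2}, or a direct summand of its complexification. We use left modules, so that $F_q=F^{-q}$ on a variation of Hodge structure. Put
\[p(M)=\min\{q:F_qM\neq0\}-\dim B,\qquad h(M)=-p(\DD M).\]
Thus $p(M)$ is the first index of the associated right module. It does not decrease on passing to subquotients or to finite direct images. Both $p$ and $h$ increase by $1$ under the Tate twist $M\mapsto M(1)$. If $h(M)\leq q$, then $F_qM=M$ on a dense open set.

We recall the properties of the $V$-filtration along a coordinate hyperplane $u=0$, indexed so that $u\partial_u-\alpha$ is nilpotent on $\gr^\alpha=V^\alpha/V^{>\alpha}$ (c.f. \cite[\S\S 3.1, 3.2, 5.1, 5.2]{Sa1}, \cite[\S 2]{Sa2}). The maps $u:\gr^{\alpha-1}\to\gr^\alpha$ and $\partial_u:\gr^\alpha\to\gr^{\alpha-1}$ are bijective for $\alpha\neq0$, and
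\begin{equation}\label{ax}
uF_qV^\alpha=F_qV^{\alpha+1}\quad(\alpha>-1),\qquad
\partial_uF_q\gr^\alpha=F_{q+1}\gr^{\alpha-1}\quad(\alpha<0).
\end{equation}
A section of $V^{>-1}$ lies in $F_q$ as soon as it does so outside $u=0$. If $M$ has no quotient supported on $u=0$, then
\begin{equation}\label{min}
F_qM=\sum_{j\geq0}\partial_u^jF_{q-j}V^{>-1}.
\end{equation}
For $\alpha\leq0$, the module $\gr^\alpha M$ with its induced filtration is a Hodge module on the hyperplane. It is a summand of the nearby cycles $\psi M$ for $-1<\alpha\leq0$, it is $\varphi_1M(1)$ for $\alpha=-1$, and $\gr^{\alpha-1}M\cong\gr^\alpha M(1)$ for $\alpha<0$. The operator $u\partial_u-\alpha$ lowers its filtration $W$. The map $u:\gr^{-1}M\to\gr^0M$ is strict for $F$, and its cokernel is $V^0/uV^{-1}=M/uM$. Finally
\begin{equation}\label{dual}
\DD\psi M=\psi\DD M(-1),\qquad \DD\varphi_1M=\varphi_1\DD M,
\end{equation}
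where the first isomorphism exchanges the indices $\alpha$ and $-1-\alpha$ in $(-1,0)$. In particular
\begin{equation}\label{hgr}
h(\gr^\alpha M)\leq h(M)-\alpha,\qquad \alpha\leq0.
\end{equation}

A section of $M$ has {\it weight} $\nu$ if it is killed by a power of $\chi-\nu$. We call $M$ {\it graded} if every $F_qM$ is spanned by sections of rational weights. This holds for $\C^*$-equivariant Hodge modules, and it passes to subquotients and to $\gr^\alpha$. If $u$ has weight $d$, a section of $V^\alpha$ of weight $\nu$ has a class of weight $\nu-\alpha d$ in $\gr^\alpha$. The first lemma is close to the results on monodromic Hodge modules in \cite{CD}.

\begin{lem}\label{lemA}
Let $M$ be a graded Hodge module. Then
\begin{itemize}
\item[(a)] $F_qM$ is generated by sections of weight $\leq0$.
\item[(b)] Every $\O$-linear map $F_qM\to\O$ of weight $0$ extends to a morphism of $\mathcal D$-modules $M\to\O$.
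\end{itemize}
\end{lem}

\begin{proof}
We argue by induction on $\dim B$, the case of a point being trivial. Let $u$ be a coordinate, of weight $d$. By (\ref{ax}) we have $F_qV^{>0}\subset uF_q$. The quotient $F_q/F_qV^{>0}$ has a finite filtration with pieces $F_q\gr^\alpha$, $\alpha\leq0$. By induction each piece is generated by classes of sections of weight $\leq\alpha d$. Nakayama's lemma gives (a).

Next we show, again by induction, that a section $\sigma\in F_q\cap\m M$ of weight $0$ lies in $\m F_q$. The pieces with $\alpha<0$ are generated in negative weights, so modulo $\m F_q$ we may assume $\sigma\in F_qV^0$. Applying the induction hypothesis to $M/uM$, we may further assume that the class of $\sigma$ in $\gr^0$ lies in $u\gr^{-1}$. By strictness it lies in $uF_q\gr^{-1}$, and so $\sigma\in uF_q$.

Given $P:F_qM\to\O$ of weight $0$, it follows that $\sigma\mapsto P(\sigma)(0)$ extends to a linear form $\ell$ on $M/\m M$. This space is concentrated in weight $0$, because $\chi M\subset \m M$. Hence $\sigma\mapsto\sum_\nu\ell(\partial^\nu\sigma)y^\nu/\nu!$, where $y$ denotes the coordinates, is a $\mathcal D$-linear map $M\to\O$ of weight $0$. It agrees with $P$ on the sections of weight $\leq0$, and so on $F_qM$ by (a).
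\end{proof}

Suppose that the coordinates of $B$ are $u_1,\dots,u_r,\lambda$. We say that a finite graded $\O$-module $N$ is {\it $\nu$-small} if the quotient of $N/\langle u_1,\dots,u_r\rangle N$ by the submodule generated by the elements of weight $\leq\nu$ is killed by a power of $\lambda$. This property passes to quotients and extensions.

\begin{lem}\label{lemB}
Suppose that $u_1,\dots,u_r$ have weights $\geq d>0$. If $M$ is graded and $H\geq h(M)$ is a real number, then $\gr^F_qM$ is $\nu$-small for $\nu=-d\max(0,q-H)$.
\end{lem}

\begin{proof}
For $r=0$ use Lemma \ref{lemA}(a) if $q\leq H$, and the fact that $\gr^F_qM$ is torsion if $q>H$. For $r>0$ take the $V$-filtration along $u_r$. The part $V^{>0}\gr^F_qM$ lies in $u_r\gr_q^FM$. By (\ref{hgr}) and induction, the piece with index $\alpha\leq0$ is small with respect to the weight
\[\alpha d-d\max(0,q-H+\alpha)\leq-d\max(0,q-H).\qedhere\]
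\end{proof}

The last lemma uses the absence of linear terms in $f$. By the {\it weight as a form} of a section we mean its weight plus the sum of the weights of the coordinates.

\begin{lem}\label{lemC}
Let $M\neq0$ be a graded Hodge module on the $(x,\lambda)$-space, whose support meets $\{\lambda=f_1=\dots=f_r=0\}$ only at the origin. Then the first non-zero $F_qM$ contains a non-zero section whose weight as a form is at most $1+(d_1+\dots+d_r)/2$.
\end{lem}

\begin{proof}
We may replace $M$ by a simple constituent with the same $p(M)$. Let $Z$ be its support. If $Z=\{0\}$, the first Hodge piece has weight $0$ as a form. Otherwise choose a coordinate $y$, of weight $w$, which does not vanish on $Z$. By (\ref{min}), (\ref{ax}) and Nakayama's lemma, the first Hodge piece of $M$ induces the first Hodge piece of some $\gr^\alpha M\neq0$ with $-1<\alpha\leq0$. Lifting a section from $\gr^\alpha M$ to $M$ adds $(\alpha+1)w\leq w$ to its weight as a form. We repeat the process with $\gr^\alpha M$, whose support has smaller dimension.

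It remains to choose the coordinates. We take $y=\lambda$ if possible, which happens at most once. Suppose that $Z\subset\{\lambda=0\}$ has dimension $j>0$. Then $j\leq r$ and at least $j$ of the functions $f_1,\dots,f_r$ are non-zero on $Z$. Among them is some $f_l$ with $l\geq j$. One of its monomials is non-zero on $Z$, and this monomial has at least two factors. So we can choose $y$ of weight $\leq d_l/2\leq d_j/2$. Each value of $j$ occurs at most once.
\end{proof}

\section{The Gauss-Manin System of a Negative Unfolding}
\label{sec:3}

Let $\Phi$ be a negative unfolding. Add to each $\Phi_i$ all the non-constant monomials in $x$ of degree $<d_i$, with indeterminate coefficients $s$, and keep the notation $\Phi$. We obtain a flat $\C^*$-equivariant map between affine spaces with positive weights
\[\pi(x,\lambda,s)=(\Phi(x,\lambda,s),\lambda,s)=(u,\lambda,s)\in\B.\]
By homogeneity, the fibers $X_b$ for small $b$ retract onto the fibers of a local deformation of $X$. So all the $X_b$ have isolated singularities, their reduced homology is concentrated in degree $m$, and
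\begin{equation}\label{rank}
\dim H_m(X_b,\Q)=\mu-\sum_{x\in X_b}\mu(X_b,x)
\end{equation}
(c.f. \cite{Lo}). In weighted projective space the fibers are compactified by a fixed divisor $D=[(X\setminus0)/\C^*]$, near which they form a smooth family of orbifold pairs. Therefore the direct image of the constant sheaf commutes with base change and with vanishing cycles, as it does for a proper map.

For a coordinate subspace $B\subset\B$ of dimension $b$, put
\[\G_B=\mathcal H^0\pi_*\Q^H_{\pi^{-1}(B)}[m+b],\qquad \M_B=\DD\G_B(-b).\]
These are graded Hodge modules. As $\pi^{-1}(B)$ is a complete intersection, its shifted constant sheaf is perverse. The vanishing cycles of this sheaf with respect to submersive functions on $B$ are supported on the critical locus of $\pi$, which is finite over $\B$. Hence the other perverse direct images are local systems. The general fiber shows that only one is non-zero, namely the constant one given by $H^0$. Thus $\G_B$ has underlying complex $R^m\pi_*\Q[b]$, and the general fiber of $\M_B$ is $H_m(X_b)$. By duality:
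\begin{itemize}
\item the local cohomology $\mathcal H^j_Z(\M_B)$ vanishes for $j<\operatorname{codim}Z$;
\item if $B'=\{u=0\}$ is a coordinate hyperplane in $B$, then $\M_{B'}=V^0\M_B/uV^{-1}\M_B$, with the filtration induced by $F_qV^0$.
\end{itemize}
We write $\M=\M_\B$, and $\Delta\subset\B$ for the discriminant.

\begin{lem}\label{nodes}
Outside a subset of codimension two in $\B$, the fibers of $\pi$ have only nodes. Every component of the characteristic variety of $\M$ projects onto $\B$ or onto a hypersurface.
\end{lem}

\begin{proof}
Consider the points $(x,\lambda,s,[t])$ with $\sum t_l\,d_x\Phi_l=0$. Their image in $\B$ is $\Delta$, and their image in the projective cotangent bundle contains the projectivized characteristic variety. Let $\Sigma_i$ be the part where $t_1=\dots=t_{i-1}=0$ and $t_i=1$.

Call $x_j$ heavy if $w_j\geq d_i$, and let $r$ be the number of heavy variables. They do not occur in $\Phi_i,\dots,\Phi_c$. Since $X$ is an \textsc{icis}, $f_1,\dots,f_{i-1}$ have only the trivial zero on the space of heavy variables, so $r\leq i-1$. The equations of $\Sigma_i$ just determine the $n-r$ linear coefficients of $\Phi_i$. Hence $\Sigma_i$ is an affine space of dimension $\dim\B-i+r$, and only the case $r=i-1$ matters.

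In that case, at a general point of $\Sigma_i$ the map $(\Phi_1,\dots,\Phi_{i-1})$ is \'etale in the heavy variables, and $(\Phi_{i+1},\dots,\Phi_c)$ is submersive in the others. So the singularity of the fiber is that of $\Phi_i$ on a smooth level set of $(\Phi_{i+1},\dots,\Phi_c)$. The critical scheme of this function is a fiber of the map from $\Sigma_i$ given by $\lambda$, $s$, $u_{i+1},\dots,u_c$ and the heavy variables. This map is generically finite between spaces of equal dimension, hence generically \'etale. So the singularity is a node, and $\Sigma_i$ is generically finite over its image in $\B$.
\end{proof}

{\it For the rest of this section we assume $\rho>0$.} Let $\omega=dx/d\Phi$ be the relative volume form. Let $L_0$ be the $\O$-module of cohomology classes $[g\omega]$ over $\B\setminus\Delta$, where $g$ is a polynomial, and let $L_1$ be the module generated by $L_0$ and its first covariant derivatives. Near the origin $L_0$ is the Brieskorn lattice of \cite{Gr1}. In particular it is coherent of rank $\mu$, and its analytification contains the classes of all holomorphic relative $m$-forms. We regard the dual modules $L_0^\vee$, $L_1^\vee$ as modules of homology classes.

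\begin{prop}\label{prop-dual}
We have $F_{m-1}\M=L_0^\vee$.
\end{prop}

\begin{proof}
For a smooth fiber, $F^mH^m$ consists of the forms with logarithmic poles along $D$. These are the $g\omega$ with $\deg g\leq-\rho$, so $F^mH^m=0$. This gives the equality outside $\Delta$.

Near a general point of $\Delta$, let $\delta$ be a local equation and $\gamma_1,\dots,\gamma_r$ the vanishing cycles of the nodes. They are independent by (\ref{rank}), and of Hodge type $(-\lceil m/2\rceil,-\lceil m/2\rceil)$. For $\alpha<0$ the non-zero $\gr^\alpha\M$ are spanned by the $\delta^\alpha\gamma_l$. Since $V^{>-1}\subset F_{m-1}$, relation (\ref{ax}) gives
\[F_{m-1}\M=V^{>-1}+\sum_l\O\,\delta^{-(m-1)/2}\gamma_l.\]
The dual of this lattice consists of the cohomology classes $\eta\in V^0$ with $\int_{\gamma_l}\eta\in\delta^{(m-1)/2}\O$ for all $l$. It contains $L_0$, and the leading coefficient of $\int_{\gamma_l}g\omega$ is a non-zero multiple of the value of $g$ at the $l$-th node. So, modulo $L_0$, any such $\eta$ vanishes on the $\gamma_l$. It is then a holomorphic combination of flat classes coming from the singular fiber. These are represented by closed holomorphic forms on a Stein neighborhood of that fiber, and hence lie in $L_0$.

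Thus the equality holds outside a set $Z$ of codimension two, and $F_{m-1}\M\subset L_0^\vee$. Conversely, a section of $L_0^\vee$ extends to a section of $\M$, because $\mathcal H^1_Z(\M)=0$. Its class modulo $F_{m-1}$ is supported on $Z$. But $\gr^F\M$ is Cohen-Macaulay \cite[5.1.13]{Sa1}, so by Lemma \ref{nodes} it has no non-zero section supported over $Z$.
\end{proof}

For a vector $g$ of polynomials put $\kappa(g)=-\sum_i\nabla_{\partial_{u_i}}[g_i\omega]$. If $g$ has weight $\nu$, then $\kappa(g)$ has weight $\rho+\nu$. For $y$ equal to $\lambda$ or to one of the $s$, differentiation under the integral sign gives
\begin{equation}\label{gm}
\nabla_{\partial_y}[g\omega]=[\partial_yg\,\omega]+\kappa(g\,\partial_y\Phi),\qquad
\kappa(g\,\partial_{x_j}\Phi)=-[\partial_{x_j}g\,\omega],
\end{equation}
where now $g$ is a single polynomial.

\begin{cor}\label{cor-sigma}
There is a section $\sigma_0\in F_{m-1}\M$ of weight $k-\rho$, whose first derivatives also lie in $F_{m-1}\M$, such that $\langle\nabla_{\partial_\lambda}[\omega],\sigma_0\rangle=k\lambda^{k-1}$.
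\end{cor}

\begin{proof}
All the weights in $L_0$ are positive, so the Euler relation gives $L_0\subset\m L_1$. By (\ref{gm}), $\kappa$ then induces a surjection $T^1_X\to L_1/\m L_1$. As $L_1$ has rank $\mu=\tau$ \cite{Gr2}, it is free and this surjection is bijective. So there is $\sigma_0\in L_1^\vee$ of weight $k-\rho$ with $\langle\kappa(g_k),\sigma_0\rangle=1$. It pairs to zero with $\kappa(g_j)$ for $j>k$, since the result has negative weight. By Leibniz's rule, $\sigma_0$ and its first derivatives lie in $L_0^\vee$.
\end{proof}

We now restrict to the flag
\[B_i=\{s=0,\ u_{i+1}=\dots=u_c=0\},\qquad 0\leq i\leq c,\]
and write $\G_i$, $\M_i$ for the corresponding modules. The $V$-filtration of $\M_i$ is taken along $u_i=0$. Put
\[e_i=\frac{1}{d_i}\Big(\rho+\frac{d_1+\dots+d_{i-1}}{2}\Big).\]

\begin{prop}\label{prop-level}
For $1\leq i\leq c$ and $\alpha<0$ we have $h(\gr^\alpha\M_i)\leq m-1-e_i-\alpha$.
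\end{prop}

\begin{proof}
It suffices to take $-1\leq\alpha<0$. The variety $Y=\pi^{-1}(B_i)$ is the complete intersection $\{\Phi_{i+1}=\dots=\Phi_c=0\}$ in the $(x,\lambda)$-space, of dimension $N=m+i+1$. We first bound a minimal exponent (c.f. \cite{CDMO}) of the function $\Phi_i$ on $Y$.

The right module underlying $\mathcal H=\DD(\Q^H_Y[N])(-N)$ is the local cohomology of the sheaf of top forms along $Y$. By \cite{MP} its Hodge filtration is contained in the filtration by the order of the pole. So after the graph embedding $t=\Phi_i$, the piece $F_{q-N}$ of this right module lies in the span of the elements
\[\frac{g\,dx\,d\lambda}{\prod_{l>i}\Phi_l^{a_l+1}}\otimes\partial_t^{a_i},\qquad a_i+\dots+a_c\leq q.\]
As $d_l\leq d_i$ for $l>i$, these have weight at least $\rho+1+d_1+\dots+d_i-qd_i$. Their classes in $\gr^\alpha\mathcal H$ have weight as forms at least
\[\rho+1+d_1+\dots+d_{i-1}-(q+\alpha)d_i.\]
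The module $\gr^\alpha\mathcal H$ is supported where $(\Phi_i,\dots,\Phi_c)$ vanishes and is not submersive. Since $X$ is an \textsc{icis}, Lemma \ref{lemC} applies with $r=i-1$. For the first $q$ such that $F_{q-N}$ induces a non-zero piece of $\gr^\alpha\mathcal H$, it gives $q+\alpha\geq e_i$. That is,
\[p(\gr^\alpha\mathcal H)\geq e_i-\alpha-N+1.\]

The filtration $W$ of $\Q_Y^H[N]$ has no jumps above $N$. By polarizability, each simple constituent of $\Q_Y^H[N]$ is therefore a non-negative Tate twist of a constituent of $\mathcal H$. So the same bound holds for $\Q^H_Y[N]$, and for $\G_i$ by finite direct image. Finally $\DD\M_i=\G_i(i+1)$, and (\ref{dual}) gives
\[\DD\gr^\alpha\M_i=\gr^{-1-\alpha}\G_i(i)\quad(-1<\alpha<0),\qquad \DD\gr^{-1}\M_i=\gr^{-1}\G_i(i-1).\]
In both cases the stated inequality follows.
\end{proof}

\begin{cor}\label{cor-desc}
For $1\leq i\leq c$, near a general point of $B_{i-1}$ we have
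\begin{equation}\label{gen}
V^{>-e_i-1}\M_i\subset F_{m-1}\M_i.
\end{equation}
Pairing with $[\omega]$ induces $\O$-linear maps $P_i:F_{m-1}\M_i\to\O_{B_i}$ of weight $\rho$, such that $P_{i-1}(\bar\sigma)=P_i(\sigma)|_{u_i=0}$ whenever $\bar\sigma$ is the class of $\sigma\in F_{m-1}V^0\M_i$.
\end{cor}

\begin{proof}
Setting the coordinates $s$ equal to zero one at a time produces no vanishing cycles. So $F_q\M_c$ is the restriction of $F_q\M$, and Proposition \ref{prop-dual} gives $P_c$. Also $F_{m-1}\M_c=\M_c$ generically.

Suppose that $P_i$ is defined and that $F_{m-1}\M_i=\M_i$ generically. Then $V^{>-1}\subset F_{m-1}$ near a general point of $B_{i-1}$. For $-e_i-1<\alpha<0$ the integer $h(\gr^\alpha\M_i)$ is at most $m-1$, which gives (\ref{gen}). In particular $V^{-1}\subset F_{m-1}$ there. Hence $P_i$ maps $F_{m-1}\cap uV^{-1}$ to functions vanishing on $B_{i-1}$. So $P_{i-1}$ is well defined, and $F_{m-1}\M_{i-1}=\M_{i-1}$ generically.
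\end{proof}

\section{Varchenko Theorems for Complete Intersections}
\label{sec:4}

Theorem \ref{thm-main} follows from the next proposition together with Theorems \ref{thm-main1} and \ref{thm-main2}.

\begin{prop}\label{prop-red}
If $S_\mu\neq S_+$, then there is a negative unfolding such that $X_1$ is $\Q$-acyclic and has exactly one singular point.
\end{prop}

\begin{proof}
Represent $S$ by a small polydisc. The set $S_\mu$ is closed by semicontinuity of the Milnor number. It is invariant under the flow $s_j\mapsto t^{-\nu_j}s_j$, where $\nu_j$ is the weight of $h_j$, as long as the trajectory stays in the polydisc. Take a sequence of points of $S_\mu\setminus S_+$ tending to $0$. Move each of them, with $t\geq1$ increasing, until the part with $\nu_j<0$ has a fixed small norm. The other coordinates do not grow. Any limit point $s\neq 0$ lies in $S_\mu$ and involves only the $h_j$ of negative weight. Then $f+\sum\lambda^{-\nu_j}s_jh_j$ is a negative unfolding, and (\ref{rank}) gives the assertion.
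\end{proof}

We begin with the rational case, where the number of singular points plays no role.

\begin{thm}\label{thm-main1}
If $\rho>0$, then $H_m(X_1,\Q)\neq0$ for every negative unfolding.
\end{thm}

\begin{proof}
Suppose that $H_m(X_1,\Q)=0$, so that $\M_0$ vanishes for $\lambda\neq0$. Let $\Lambda_i$ be the module of sections of $F_{m-1}\M_i$ whose first derivatives also lie in $F_{m-1}\M_i$. It contains $F_{m-2}\M_i$. Define
\[\theta_i:\Lambda_i\to\O_{B_i},\qquad\theta_i(\sigma)=\lambda\big(\partial_\lambda P_i(\sigma)-P_i(\partial_\lambda\sigma)\big).\]
This map is $\O$-linear of weight $\rho$, and its values are divisible by $\lambda$. Hence
\begin{equation}\label{low}
\theta_i(\sigma)=0\quad\text{if $\sigma$ has weight $\leq-\rho$}.
\end{equation}
The same formula defines $\theta_i$ on all of $\M_i$ over a dense open set. By (\ref{gen}) it also defines it, with regular values, on $V^{>-e_i-1}$ near a general point of $B_{i-1}$.

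Corollary \ref{cor-sigma} gives an element of $\Lambda_c$ on which $\theta_c$ takes the value $k\lambda^k$. We obtain a contradiction by proving, by induction on $i$, that
\begin{equation}\label{goal}
\theta_i(\Lambda_i)\subset\langle u_1,\dots,u_i\rangle.
\end{equation}

\medskip
\noindent (1) Case $i=1$.
\medskip

We show that $\theta_1$ vanishes on all of $\M_1$ over a dense open set. Write $u=u_1$, $d=d_1$ and $e=e_1=\rho/d$. For $\lambda\neq0$ the map $u:\gr^{\alpha-1}\to\gr^\alpha$ is onto for every $\alpha$, including $\alpha=0$, because $\M_0$ vanishes there. So $V^{>-e-1+j}=u^jV^{>-e-1}$ for $j\geq0$. Thus, near a general point of $B_0$,
\begin{equation}\label{order}
P_1(V^\alpha)+\theta_1(V^\alpha)\subset\langle u^{\lceil\alpha+e\rceil}\rangle,\qquad\alpha>-e-1.
\end{equation}
By the proof of Lemma \ref{lemA}(a), $F_{m-2}\M_1$ is generated by sections $\sigma\in V^\alpha$, $\alpha\leq0$, of weight $\leq\alpha d$. For such a section, $\theta_1(\sigma)$ has degree $\leq(\alpha+e)d$. It is divisible by $\lambda$, and by $u^{\lceil\alpha+e\rceil}$ if $\alpha+e>0$. Hence $\theta_1(F_{m-2}\M_1)=0$.

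Now pull back $\M_1|_{u\neq0}$ by $u=v^d$, and let $M$ be the intermediate extension to the $(v,\lambda)$-plane. Over $v\neq0$ the map $P=v^{-\rho}P_1$ is defined on $F_{m-1}M$ and has weight $0$. On $F_{m-2}M$ it commutes with $\partial_\lambda$ and with $\chi$, hence with $\partial_v$.

Near a general point of $v=0$, the module $V^{>-1}M$ is generated by sections $v^l\sigma$ with $\sigma\in V^\alpha\M_1$, $\alpha>-1$ and $l+d\alpha>-1$. By (\ref{order}), $P$ is regular on them. By (\ref{min}) it is then regular on all of $F_{m-1}M$, and so it is horizontal by Lemma \ref{lemA}(b). As $F_{m-1}M=M$ generically, this proves that $\theta_1=0$.

\medskip
\noindent (2) Case $i=2$.
\medskip

We first note that for every $i$
\begin{equation}\label{split}
\Lambda_i=F_{m-2}\M_i+\Lambda_i\cap V^0.
\end{equation}
Indeed, let $\sigma\in\Lambda_i\cap V^\alpha$ with $\alpha<0$. Then $\partial_{u_i}\sigma\in F_{m-1}V^{\alpha-1}$. By (\ref{ax}) and the injectivity of $\partial_{u_i}$ on $\gr^\alpha$, we get $\sigma\in F_{m-2}V^\alpha+V^{>\alpha}$, and we iterate.

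Put $e=\rho/d_2\leq e_2$. We have $V^{>-e}=u_2V^{>-e-1}+V^0$. Near a general point of $B_1$, the values of $\theta_2$ on the first summand are divisible by $u_2$. The same holds on the second summand, since $\theta_1=0$. So $\theta_2(\Lambda_2\cap V^{>-e})\subset\langle u_2\rangle$. By Lemma \ref{lemA}(a), the quotient $F_{m-2}/F_{m-2}V^{>-e}$ is generated by sections of weight $\leq-ed_2=-\rho$. Now (\ref{low}) and (\ref{split}) give (\ref{goal}).

\medskip
\noindent (3) Case $i\geq3$.
\medskip

Here $(d_1+\dots+d_{i-1})/2\geq d_i$, so that $(e_i-1)d_i\geq\rho$. The image of $\Lambda_i\cap V^0$ in $\M_{i-1}$ lies in $\Lambda_{i-1}$, so (\ref{goal}) holds on $\Lambda_i\cap V^0$ by induction. Hence $\theta_i$ induces a map
\[T=\frac{F_{m-2}\M_i}{F_{m-2}V^0+u_iF_{m-2}\M_i}\longrightarrow\frac{\O_{B_i}}{\langle u_1,\dots,u_i\rangle}=\C[\lambda].\]
By (\ref{split}) we must show that this map is zero. By (\ref{low}) it suffices to show that $T$ is $(-\rho)$-small.

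Filter $T$ by $V$ and then by $W$. The finitely many pieces are quotients of modules $F_{m-2}M$, where $M=\gr^W_l\gr^\alpha\M_i$ and $\alpha<0$. On $M$ the operator $u_i\partial_{u_i}$ is the non-zero scalar $\alpha$, and $u_i\partial_{u_i}F_{m-3}\M_i\subset u_iF_{m-2}\M_i$. So these pieces are in fact quotients of $\gr^F_{m-2}M$. By Lemma \ref{lemB} and Proposition \ref{prop-level} they are small with respect to the weight
\[\alpha d_i-d_i\max(0,e_i-1+\alpha)\leq-(e_i-1)d_i\leq-\rho.\]
This proves (\ref{goal}) and the theorem.
\end{proof}

We turn to the non-rational case.

\begin{thm}\label{thm-main2}
If $\rho\leq0$ and $m\geq2$, there is no negative unfolding such that $X_1$ is $\Q$-acyclic with exactly one singular point.
\end{thm}

\begin{proof}
Suppose that there is one, with singular point $o$, and put $a=-\rho\geq0$. The coordinate ring $A$ of $X_1$ is filtered by the degree, and its associated graded ring is the coordinate ring $R$ of $X$. The compactification
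\[\overline X_1=[(\Phi^{-1}(0)\setminus0)/\C^*]=X_1\cup D\]
is a smooth orbifold near $D$. There $\omega$ generates $\Omega^m(\log D)(-aD)$.

Let $Y_0\to\overline X_1$ resolve the point $o$, with normal crossing exceptional divisor $E$. For a divisor $G\geq0$ supported on $E$ and an integer $b$, put
\[\K_b^\bullet=\Omega^\bullet_{Y_0}(\log(D+E))(G-bD).\]
If $b\geq1$, the hypercohomology of this complex is $H^*(\overline X_1\setminus o,D)$. By Lefschetz duality this is $H_{2m-*}(X_1,o)=0$.

Let $\phi\in A$ be non-zero with $\phi(o)=0$, and let $\beta>0$ be rational. Suppose that $|\phi|^{2\beta}|\omega|^2$ is integrable near $o$, and that $\beta\deg\phi<b$. Take for $G$ the part of $\lceil\beta\operatorname{div}\phi\rceil-E$ supported on $E$. Then $\omega$ is a section of $\K_a^m$. Let $Y\to Y_0$ be a modification, isomorphic over $X_1\setminus\phi^{-1}(0)$, such that the complement $\Gamma$ of this set has normal crossings. Put
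\[\LL^\bullet=\Omega_Y^\bullet(\log\Gamma)(\lceil\beta\operatorname{div}\phi\rceil-\Gamma),\]
with the ordinary differential. The pull-back of $G-bD$ has smaller coefficient than $\beta\operatorname{div}\phi$ along each component of $\Gamma$. So pulling back forms gives a map $\K_b^\bullet\to\LL^\bullet$.

\begin{clm}\label{clm}
We have $H^q(Y,\LL^j)=0$ for $j+q<m$. For each $j$, the map $\mathbb H^m(\K_b^{\geq j})\to\mathbb H^m(\LL^{\geq j})$ is zero.
\end{clm}

\begin{proof}
The first assertion is the vanishing theorem of \cite[\S\S 3, 6]{EV}, whose proof applies to orbifolds. Namely, multiplication by $\phi^\beta$ identifies $\LL^j$ with an eigensheaf of $\Omega^j(\log\Gamma')(-\Gamma')$, where $\Gamma'$ is the boundary of the cyclic cover defined by $\phi^\beta$. This cover has quotient singularities, so its Hodge spectral sequence degenerates \cite{St}. It abuts to the compactly supported cohomology of a smooth affine variety of dimension $m$, which is zero in degrees $<m$.

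It follows that $\mathbb H^m(\LL^{\geq j})$ injects into $\mathbb H^m(\LL^\bullet)$ for the ordinary differential as well. The second assertion now follows from $\mathbb H^m(\K_b^\bullet)=0$.
\end{proof}

We next produce suitable functions $\phi$. For an integer $l\geq1$, let $\mathfrak a_l$ be the ideal of those $\phi\in A$ with $\phi(o)=0$ for which $|\phi|^{2/l}|\omega|^2$ is integrable near $o$. Its colength is $\max(1,\delta_l(X_1,o))$, where $\delta_l$ is the $L^2$-plurigenus of \cite{Wa}. By Ishii's theorem \cite{Is}, $\delta_l$ is upper semicontinuous in flat families of normal isolated singularities. Since $\delta_l(X,0)=\dim R_{\leq la}$, we get $\dim A/\mathfrak a_l\leq\dim A_{\leq la}$.

On the other hand $\mathfrak a_l\cap A_{\leq la}=0$. This is clear for $a=0$. For $a\geq1$, apply Claim \ref{clm} to a non-zero element of the intersection, with $b=a$, $j=m$ and $\beta$ slightly less than $1/l$. It would give $\omega=0$. Therefore
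\[A=A_{\leq la}\oplus\mathfrak a_l.\]

Take $l$ so large that some common multiple $N$ of the weights satisfies $la<N<l(a+1)$. Then $\mathfrak a_l\cap A_{\leq N}$ maps onto $R_N$. So this linear system has no base points on $D$, and its base locus is finite. Let $Y$ resolve its base ideal. Let $\phi,\phi'$ be general members, with moving parts $Z,Z'$. We take $\beta=1/l$ and $b=a+1$.

The quotient $\K_a^\bullet/\K_{a+1}^\bullet$ is the complex of forms of weight $\rho$ on $X\setminus0$. It contains the contraction $\eta_0$ of $\omega$ with the Euler field of $X$, and $d\eta_0=\rho\omega$. Choose local lifts $\eta_U\in\K_a^{m-1}$ of $\eta_0$. Then $(\eta_U-\eta_{U'},\,d\eta_U-\rho\omega)$ defines a class in $\mathbb H^m(\K_{a+1}^{\geq m-1})$. By Claim \ref{clm} its image in $\mathbb H^m(\LL^{\geq m-1})$ is zero. So the $\eta_U$ can be corrected by sections of $\LL^{m-1}$ so as to glue to a global form $\eta$. This form has leading term $\eta_0$ along $D$ and at most a logarithmic pole along $Z$.

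In the same way $\phi'$ gives a form $\eta'$. The difference $\eta-\eta'$ is a section of the sheaf $\LL^{m-1}$ attached to the function $\phi\phi'$ and the exponent $\beta/2$. By Claim \ref{clm} it is zero. Hence $\eta$ has no pole along $Z$, and is regular on $X_1$ outside a finite set.

Since $X_1$ is normal, $\eta=\iota_\xi\omega$ for a derivation $\xi$ of $A$. Its behavior along $D$ means that $\xi$ preserves the filtration and induces the Euler derivation on $R$. So $\xi$ extends to a $\C[\lambda]$-linear derivation of the Rees algebra $\C[x,\lambda]/\langle\Phi\rangle$, which agrees modulo $\lambda$ with the Euler field $\chi$ of the $(x,\lambda)$-space. Then
\[\frac{\chi-\xi}{\lambda}=\partial_\lambda+\sum_{j\geq 0}\lambda^j\xi_j\]
is tangent to $\Phi^{-1}(0)$, where the $\xi_j$ are vector fields in $x$. Apply it to $\Phi$ and take the coefficient of $\lambda^{k-1}$. As $\Phi\equiv f$ modulo $\lambda^k$, we obtain
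\[kg_k+\xi_{k-1}(f)\equiv0\pmod{\langle f_1,\dots,f_c\rangle}.\]
Thus $g_k$ is zero in $T^1_X$, which contradicts the definition of a negative unfolding.
\end{proof}

\end{document}
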